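\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Id{\mathrm{Id}}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\GG{\mathfrak G}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title[Finitely smooth classification of hyperbolic dynamics]{Finitely smooth classification of hyperbolic dynamics under exponential and polynomial behaviour}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

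\begin{abstract}
For every real $s\ge1$ and in every dimension, we give a necessary and sufficient condition for two smooth hyperbolic systems to be locally conjugate by a change of coordinates with more than $s$ derivatives. No non-resonance or spectral gap condition is imposed, and neither system has to be linear. The condition is that the normal forms, truncated to a finite set of monomials determined by $s$ and the spectrum, are conjugate in a finite-dimensional group. It applies to diffeomorphisms, to vector fields, and to nonautonomous systems whose exponential or polynomial dichotomy spectrum is finite. The main step assigns to a conjugacy Taylor coefficients of orders that may far exceed its smoothness, and shows that they obey the chain rule.

\vskip 0.2cm
{\bf AMS (2020) subject classification:} 37C15, 37G05, 37C60
\end{abstract}

\maketitle

\section{Introduction}

The dynamics near a hyperbolic fixed point is classified at both ends of the scale of regularity. By the theorem of Grobman and Hartman \cite{Gro,Har1}, its topological type is that of the linear part. By the theorem of Sternberg and Chen \cite{Ste,Chen}, two $C^\infty$ germs are $C^\infty$ conjugate exactly when their Taylor series are formally conjugate. Applications usually need something in between, namely a conjugacy with a given finite number of derivatives. In that range some resonant terms can be removed, others cannot, and the degree of a term does not tell which case occurs.

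The same question arises for nonautonomous systems $x_{n+1}=F_n(x_n)$ and $y_{n+1}=G_n(y_n)$. Here one looks for changes of coordinates satisfying
\begin{equation}\label{conj}
H_{n+1}\circ F_n=G_n\circ H_n
\end{equation}
with controlled derivatives. Backes, Dragi\v cevi\'c and Zhang \cite{BDZ} construct $C^1$ solutions when $G_n$ is the linear part of $F_n$, this linear part has a polynomial dichotomy, and its spectrum satisfies gap and band conditions. Conditions of this kind exclude the harmful resonances in advance. They do not say which systems are conjugate when such resonances are present.

In this paper we solve the conjugacy problem itself. Write $C^{s+}$ for the union of the H\"older classes $C^\sigma$ with $\sigma>s$. To each monomial $x^m$ we attach a \emph{critical exponent} $\chi(m)$, defined by an elementary extremal problem that involves only the growth rates of the linear part. The finitely many resonant terms with $\chi(m)\le s$ give rise to a group $\GG_s$ of polynomial maps. We prove that
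\begin{quote}
\emph{two smooth hyperbolic germs are $C^{s+}$ conjugate if and only if their truncated normal forms are conjugate in $\GG_s$.}
\end{quote}
Arbitrary resonances, complex eigenvalues and Jordan blocks are allowed. For nonautonomous systems with finite dichotomy spectrum, exponential or polynomial, the condition is that \eqref{conj} has a bounded solution in $\GG_s$. For $s=1$, the only invariants of a germ are its linear part and a cohomology class of its mixed stable--unstable second derivative.

The main difficulty is necessity. Already for $s<2$, the group $\GG_s$ can involve monomials whose degree grows with the dimension, so one cannot differentiate \eqref{conj} and compare coefficients. We first linearize both systems by time-dependent changes of coordinates of subexponential growth. The components of the conjugacy then become eigenfunctions of a diagonal map. We show that each such eigenfunction is the sum of a unique polynomial in the monomials with $\chi(m)\le s$ and a part that can be switched off exponentially fast in time. This is reduced to a flow problem in an infinite network. The nonautonomous point of view is thus used even for a single diffeomorphism.

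Finitely smooth linearization has a long history. Sufficient spectral conditions were found by Hartman \cite{Har2}, Belitskii \cite{Bel} and Stowe \cite{Sto}; see \cite{ZLZ,TL} for recent work on $C^1$ linearization, and \cite{CDS,DZZ,BDZ,BDZ2} for nonautonomous results. The works closest to ours are those of Samovol and of Bronstein and Kopanskii. Samovol \cite{Sam72,Sam82} (see also \cite{KS}) gave a sufficient condition for removing a resonant monomial by a $C^k$ change of coordinates, which corresponds to the lower bound $\chi_0$ in Proposition~\ref{p:chi}. Bronstein and Kopanskii \cite{BK1,BK2} obtained finer sufficient conditions. Samovol also gave criteria for smooth linearization in the plane \cite{Sam89} and for $C^1$ linearization \cite{Sam91}, as well as a necessary condition for smooth linearization \cite{Sam96}. Recently, Kogelbauer and de la Llave \cite{KL} linearized analytic semisimple contractions with the H\"older regularity given by $\chi_0$. We are not aware of an earlier complete system of invariants for finitely smooth conjugacy of general hyperbolic germs.

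We borrow the treatment of flat terms from Sternberg \cite{Ste}, the deformation method from \cite{BLW}, the use of subexponential coordinates from random normal form theory \cite{LL}, and the reparametrization of time from \cite{BDZ}. Our results have three limitations. The systems are $C^\infty$, the dichotomy spectrum is a finite set, and we do not decide whether a conjugacy of class exactly $C^s$ exists when $s$ is the critical exponent of a nonlinear resonant term.

Section~\ref{s:pre} introduces normal forms and critical exponents. Section~\ref{s:jets} constructs the generalized Taylor coefficients. The classification is proved in Section~\ref{s:exp} under exponential dichotomy, in Section~\ref{s:pol} under polynomial dichotomy, and in Section~\ref{s:cont} for continuous time. Appendix A contains the network argument, and Appendix B computes critical exponents.

\section{Normal forms and critical exponents}\label{s:pre}

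Let $\Z^+$ be the set of nonnegative integers and $|\cdot|$ the maximum norm. Fix nonzero real numbers $\lambda_1,\dots,\lambda_d$, not necessarily distinct, and put
\[
\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_d),\quad S=e^{\Lambda},\quad Q=[-1,1]^d,\quad Q'=Q\cap S^{-1}Q .
\]
An index $i$ is \emph{stable} if $\lambda_i<0$ and \emph{unstable} otherwise. Accordingly, we write $x=x^-+x^+\in E^-\oplus E^+$.

Fix also $s\ge1$ and put $k=\lfloor s\rfloor$. For non-integer $\sigma>0$, let $\|\cdot\|_\sigma$ be the norm of the H\"older space $C^\sigma$, and let $\|\cdot\|_0$ be the supremum norm. On a box or on $\R^d$, the space $C^\sigma$ is an algebra, and for $k<\sigma<\sigma'<k+1$ we have
\[
\|g\circ h\|_\sigma\le C\|g\|_\sigma(1+\|Dh\|_{\sigma-1})^{k+1},\qquad
\|g\|_\sigma\le C\|g\|_0^{1-\sigma/\sigma'}\|g\|_{\sigma'}^{\sigma/\sigma'}.
\]
We use these standard facts freely, together with a bounded linear extension operator from a box to $\R^d$.

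\subsection{Systems and conjugacies}
For sequences $(F_n)$, $(G_n)$, $(A_n)$, we denote the corresponding evolutions from time $\tau$ to time $n$ by $\cF(n,\tau)$, $\cG(n,\tau)$, $\cA(n,\tau)$.

\begin{definition}\label{d:sys}
A \emph{system with exponents $\lambda$} is a sequence $F=(F_n)_{n\in\Z^+}$ of maps fixing $0$ and bounded in every $C^l$ on a common neighbourhood of $0$, such that the matrices $A_n=DF_n(0)$ are invertible, commute with $S$, and satisfy
\begin{equation}\label{exp}
\|S^{\tau-n}\cA(n,\tau)\|\le C_\eps e^{\eps|n-\tau|}\quad\text{for all $n,\tau$ and all $\eps>0$.}
\end{equation}
\end{definition}

Thus the linear part is in block diagonal form and has an exponential dichotomy with dichotomy spectrum $\{e^{\lambda_1},\dots,e^{\lambda_d}\}$. In a suitable basis, every $C^\infty$ diffeomorphism near a hyperbolic fixed point is an autonomous example, the $e^{\lambda_i}$ being the moduli of the eigenvalues. We also use the definition with $\Z$ in place of $\Z^+$.

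\begin{definition}\label{d:conj}
Two sequences $F$ and $G$ are \emph{$C^{s+}$ conjugate} if there are $\sigma>s$ and local diffeomorphisms $H_n$ fixing $0$ such that, on a neighbourhood of $0$ independent of $n$, the maps $H_n^{\pm1}$ are bounded in $C^\sigma$ uniformly in $n$ and \eqref{conj} holds.
\end{definition}

\subsection{Resonant normal forms}
The \emph{weight} of the monomial $x^m$ is $\langle m,\lambda\rangle$. A formal map or vector field is \emph{resonant} if it commutes with $S$, that is, if its $i$-th component contains only monomials of weight $\lambda_i$. A system is \emph{in normal form} if the Taylor series of every $F_n$ is resonant.

We need Borel's construction with bounds. Let $\sum_{l\ge1}g_l$ be a formal map whose homogeneous part $g_l$ has coefficients bounded by $a_l$, and let $r>0$. Take a cut-off function $\omega$ equal to $1$ near $0$ and set
\begin{equation}\label{borel}
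g(x)=\sum_{l\ge1}\omega\big(c_l(1+a_l)x\big)\,g_l(x).
\end{equation}
For $c_l$ large, independently of $a_l$, the $l$-th term has $C^{l-1}$ norm at most $r2^{-l}$. Hence $g$ has the prescribed Taylor series, $\|g\|_0\le r$, and $\|g\|_{C^l}$ is bounded by a polynomial in $a_1,\dots,a_l$.

Every system can be put in normal form by the usual Poincar\'e--Dulac argument (compare \cite{Sie}). Indeed, consider the homogeneous polynomial maps $h$ of a given degree with $S\circ h\circ S^{-1}=e^\kappa h$. By \eqref{exp}, the cocycle $h\mapsto A_n\circ h\circ A_n^{-1}$ on this space is uniformly contracting or expanding if $\kappa\ne0$. So $h_{n+1}\circ A_n-A_n\circ h_n=f_n$ has a bounded solution for bounded data, and a constant solution for constant data. We remove the non-resonant terms degree by degree and apply \eqref{borel}. The resulting change of coordinates and its inverse are bounded in every $C^l$, and are autonomous if $F$ is.

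If subexponential growth is allowed, the resonant terms can be removed too.

\begin{lemma}\label{l:temp}
Let $F$ be in normal form and let $r>0$. There are smooth maps $\Phi^\tau_n,\Psi^\tau_n\colon\R^d\to\{|x|\le r\}$, whose Taylor series are those of $\cF(n,\tau)\circ S^{\tau-n}$ and of its inverse, such that
\[
\|\Phi^\tau_n\|_{C^l}+\|\Psi^\tau_n\|_{C^l}\le C_{l,\eps}e^{\eps|n-\tau|}\quad\text{for all $l$ and all $\eps>0$.}
\]
If $F$ is autonomous, these maps depend only on $n-\tau$.
\end{lemma}

\begin{proof}
Since $S$ commutes with the Taylor series of $F_j$, the two series are compositions of $|n-\tau|$ series $(S^{-1}F_j)^{\pm1}$. These act on $l$-jets of functions by bounded matrices that are block triangular with respect to the degree. By \eqref{exp}, products of consecutive diagonal blocks grow subexponentially. A block of the whole product is a sum of $O(|n-\tau|^l)$ terms, each with at most $l$ off-diagonal factors, so it also grows subexponentially. Now apply \eqref{borel}, with bounds $a_l$ depending only on $|n-\tau|$.
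\end{proof}

Writing $\sim$ for equality of Taylor series at $0$, we have
\begin{equation}\label{lin}
\Phi^\tau_{n+1}\circ S\sim F_n\circ\Phi^\tau_n,\qquad \Psi^\tau_{n+1}\circ F_n\sim S\circ\Psi^\tau_n,\qquad \Phi^\tau_\tau\sim\Psi^\tau_\tau\sim\Id .
\end{equation}

\subsection{Critical exponents}

\begin{definition}
An \emph{escape route} is an infinite polygonal path $u$ in $[0,\infty)^d$ with $|u|\to\infty$ and with the following property: each segment is parallel to the vector obtained from $\lambda$ by replacing with $0$ the coordinates that vanish identically on that segment. The \emph{critical exponent} of $x^m$ is
\[
\chi(m)=\sup_u\ \liminf\frac{\langle m,u\rangle}{|u|},
\]
where the lower limit is taken along the route and the supremum is over all escape routes.
\end{definition}

One may think of a box with sides $e^{-u_i}$ that is moved back and forth by the flow $e^{t\Lambda}$, where a side of full length may be kept at full length. Note that $\chi$ is nondecreasing in each $m_i$ and does not change when $\lambda$ is multiplied by a nonzero number. Put
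\[
\chi_0(m)=\max_I\frac{\sum_{i\in I}m_i|\lambda_i|}{\max_{i\in I}|\lambda_i|},
\]
where $I$ runs over the nonempty sets consisting only of stable or only of unstable indices.

\begin{proposition}\label{p:chi}
\begin{itemize}
\item[(a)] For every $m$,
\[
\max_im_i\le\chi_0(m)\le\chi(m)\le\max\Big\{\sum_{\lambda_i<0}m_i,\sum_{\lambda_i>0}m_i\Big\}.
\]
\item[(b)] If $x^m$ contains only stable or only unstable variables, then $\chi(m)=\chi_0(m)$.
\item[(c)] If $\lambda=(-a_1,-a_2,a_3)$ with $0<a_1\le a_2$ and $a_3>0$, then $\chi(m)$ is the larger of $\chi_0(m)$ and
\[
\sup_{0<\vartheta<1}\min\bigg\{\frac{m_1a_1+m_2a_2(1-\vartheta)}{\max\{a_1,a_2(1-\vartheta)\}},\ \frac{m_1a_1\vartheta+m_3a_3(1-\vartheta)}{\max\{a_1\vartheta,a_3(1-\vartheta)\}}\bigg\}.
\]
\end{itemize}
\end{proposition}

The proof is in Appendix B. The proposition gives $\chi$ explicitly for all contractions and expansions, and for all spectra when $d\le3$. It can happen that $\chi>\chi_0$: for $\lambda=(-1,-2,1)$, the monomial $x_1x_2x_3$ has weight $\lambda_2$, with $\chi_0=3/2$ and $\chi=2$.

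\begin{definition}
The monomial $x^m$ is \emph{essential} if $\chi(m)\le s$. We denote by $\cP^\mu$ the span of the essential monomials of weight $\mu$. For a smooth or formal function or map $g$, we denote by $[g]$ the sum of the essential terms of its Taylor series. Finally, $\GG_s$ is the set of maps in $\cP^{\lambda_1}\times\dots\times\cP^{\lambda_d}$ with invertible linear part, with the product $h\cdot h'=[h\circ h']$.
\end{definition}

Corollary~\ref{c:group} will show that $\GG_s$ is a group. Monomials of degree at most one are essential. Essential monomials satisfy $m_i\le k$ for all $i$, and the series with $[g]=0$ form an ideal. Moreover, by Proposition~\ref{p:chi}(a) there is $s_1\in(s,k+1]$ such that $\chi(m)\ge s_1$ for every inessential monomial. \emph{From now on, $\sigma,\sigma',\sigma_1$ denote numbers in $(s,s_1)$.}

\section{Cohomological equations and essential jets}\label{s:jets}

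\subsection{Flat right-hand sides}
Put $\|f\|_{\sigma,N}=\|f\|_\sigma+\sup_{x\ne0}|f(x)|/|x|^N$.

\begin{lemma}\label{l:flat}
Let $(F_n)_{n\in\Z}$ be a system with exponents $\lambda$ defined on $\R^d$, with $F_n-A_n$ bounded in every $C^l(\R^d)$ and sufficiently small in $C^1(\R^d)$. Let $B_n$ be matrix functions with $B_n^{\pm1}$ bounded in every $C^l(\R^d)$, and put $(\cL b)_n=B_n\,(b_{n+1}\circ F_n)-b_n$. If $\sigma<\sigma'$ and $N$ is large enough, then $\cL b=f$ has a solution with
\[
\|b_n|_Q\|_{\sigma,N}\le C\sum_{\tau\in\Z}e^{-|n-\tau|}\|f_\tau\|_{\sigma',N}
\]
whenever the right-hand side is finite. The solution is given by a formula that does not depend on $\sigma,\sigma',N$ and commutes with shifts of time.
\end{lemma}

\begin{proof}
By summation, it suffices to treat a single term $f_\tau$ with $\|f_\tau\|_{\sigma',N}=1$ and to prove the estimate on every fixed box. Let $\cK^\mp=\{|x^\pm|\le2|x^\mp|\}$. Take a function $\zeta$, smooth away from $0$ and homogeneous of degree zero, with $\zeta=0$ outside $\cK^-$ and $\zeta=1$ outside $\cK^+$. Fix $\sigma_1\in(\sigma,\sigma')$. The dyadic piece of $\zeta f_\tau$ at distance $2^{-j}$ from $0$ has supremum $O(2^{-jN})$ and $C^{\sigma'}$ norm $O(2^{j\sigma'})$. By interpolation, $\|\zeta f_\tau\|_{\sigma_1}\le C$ for large $N$. Define $b$ by
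\[
b_\tau=-\zeta f_\tau,\qquad B_\tau\,(b_{\tau+1}\circ F_\tau)=(1-\zeta)f_\tau,\qquad (\cL b)_n=0\quad(n\ne\tau).
\]
Then $(\cL b)_\tau=f_\tau$ and $\|b_n\|_{\sigma_1}\le CM^{|n-\tau|}$, with $M$ independent of $N$.

Choose $q$ so that every $\cA(n,n+q)$ expands $E^-$ and contracts $E^+$ by a factor of at least $8$. As $F_n-A_n$ is $C^1$ small, $\cF(n,n+q)$ maps $\cK^-$ into itself and multiplies $|x^-|$ there by at least $4$. The same holds for $\cF(n+q,n)$, $\cK^+$ and $|x^+|$. Now $b_n(x)\ne0$ forces $\cF(\tau,n)x$ to lie in $\cK^-$ if $n\le\tau$, and in $\cK^+$ if $n>\tau$. In both cases $|\cF(\tau,n)x|\le C4^{-|n-\tau|/q}|x|$. Therefore
\[
|b_n(x)|\le C\big(M4^{-N/q}\big)^{|n-\tau|}|x|^N .
\]
For large $N$, interpolation with the $C^{\sigma_1}$ bound completes the proof.
\end{proof}

\subsection{The cost of a source}
For $\mu\in\R$ and a sequence $b=(b_n)$ of functions on $Q$, define functions on $Q'$ by
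\[
(L_\mu b)_n=e^{-\mu}\,b_{n+1}\circ S-b_n .
\]
Given $\sigma$ and $\eta\in(0,1/2]$, the \emph{cost} of a function $f$ at time $\tau\in\Z^+$ is
\[
\cC_\tau(f)=\inf\Big\{\sup_{n\ge0}e^{\eta|n-\tau|}\|b_n\|_\sigma:\ (L_\mu b)_n=\delta_{n\tau}f\text{ on $Q'$ for all }n\ge0\Big\}.
\]
It is subadditive in $f$. Up to a constant factor, it decreases when $\sigma$ or $\eta$ decreases. Lemma~\ref{l:flat}, with $F_n=S$ and $B_n=e^{-\mu}$, shows that approximate solutions suffice: for $\sigma'>\sigma$, large $N$ and any $b$,
\begin{equation}\label{approx}
\cC_\tau(f)\le C\sup_{n\ge0}e^{\eta|n-\tau|}\big(\|b_n\|_{\sigma'}+\|(L_\mu b)_n-\delta_{n\tau}f\|_{\sigma',N}\big).
\end{equation}

The next result is the core of the paper and is proved in Appendix A. For a polynomial $P$, let $|P|$ be the largest modulus of a coefficient.

\begin{proposition}\label{p:key}
\begin{itemize}
\item[(a)] Suppose that $x^m\notin\cP^\mu$. For every $\sigma$ there are $\eta>0$ and functions $b_n$, $n\in\Z$, on $\R^d$ with $\|b_n\|_\sigma\le Ce^{-\eta|n|}$ and $(L_\mu b)_n=\delta_{n0}x^m$ on $Q'$. In particular, $\sup_\tau\cC_\tau(x^m)<\infty$.
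\item[(b)] For all $\sigma,\eta$ there are $C,c>0$ such that $|P|\le Ce^{-c\tau}\cC_\tau(P)$ for all $P\in\cP^\mu$ and $\tau\in\Z^+$.
\item[(c)] For $\sigma<\sigma'$ and all sufficiently small $\eta$, there is $C$ with the following property. If $\tau\in\Z^+$ and, for all $n\ge0$, we have $(L_\mu g)_n=0$ and $\|g_n\|_{\sigma'}\le Me^{\eta|n-\tau|}$, then some $P\in\cP^\mu$ satisfies $|P|+\cC_\tau(g_\tau-P)\le CM$.
\end{itemize}
\end{proposition}

\subsection{Essential jets}
A sequence of numbers indexed by $n\in\Z^+$ is \emph{tempered} if it is $O(e^{\eps n})$ for every $\eps>0$. A sequence $g$ of functions or maps is \emph{tempered} if $\|g_n\|_\sigma$ is tempered for some $\sigma$. It is \emph{flat} if, for some $\sigma$, the sequence $\|g_n\|_{\sigma,N}$ is tempered for every $N$.

Two sequences of smooth maps with the same Taylor series and with all $C^l$ norms tempered differ by a flat sequence. Since $\sigma>1$, the property of differing by a flat sequence survives composition, on either side, with a tempered sequence of maps fixing $0$. We introduce three classes:
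\begin{itemize}
\item $\cE^\mu$ consists of the tempered sequences $g$ on $Q$ such that $L_\mu g$ is flat;
\item $\cN^\mu$ consists of the sequences $f$ such that $\cC_\tau(f_\tau)$ is tempered for some $\sigma,\eta$;
\item $\cM$ consists of the sequences of maps $\Theta_n\colon Q\to Q'$ fixing $0$ whose $i$-th component belongs to $\cE^{\lambda_i}$ for every $i$.
\end{itemize}
Operations on sequences are termwise, and a single function is identified with a constant sequence. The vector space $\cN^\mu$ contains all flat sequences, by \eqref{approx} with $b=0$. It also contains all monomials outside $\cP^\mu$, by Proposition~\ref{p:key}(a).

\begin{lemma}\label{l:ideal}
Let $g\in\cE^\nu$ and $\Theta\in\cM$. Then $g\,\cN^\mu\subset\cN^{\mu+\nu}$ and $\cN^\mu\circ\Theta\subset\cN^\mu$. The same inclusions hold with $\cE$ in place of $\cN$.
\end{lemma}

\begin{proof}
For any sequence $b$ we have
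\begin{align*}
(L_{\mu+\nu}(gb))_n&=g_n(L_\mu b)_n+e^{-\mu}(L_\nu g)_n\,(b_{n+1}\circ S),\\
(L_\mu(b\circ\Theta))_n&=(L_\mu b)_n\circ\Theta_n+e^{-\mu}\big(b_{n+1}\circ\Theta_{n+1}\circ S-b_{n+1}\circ S\circ\Theta_n\big).
\end{align*}
For $\sigma$ close to $s$ and every $N$, the last term in each line has $\|\cdot\|_{\sigma,N}$ norm at most $C_{N,\eps}e^{\eps n}\|b_{n+1}\|_\sigma$. This gives the inclusions for $\cE$. For $f\in\cN^\mu$, let $b$ realize $\cC_\tau(f_\tau)$ up to a factor $2$. Since $e^{\eps n}\le e^{\eps\tau}e^{\eps|n-\tau|}$, we conclude by applying \eqref{approx} to $gb$ and to $b\circ\Theta$, with smaller $\sigma$ and $\eta$.
\end{proof}

\begin{proposition}\label{p:jet}
For every $g\in\cE^\mu$ there is a unique $Jg\in\cP^\mu$ with $g-Jg\in\cN^\mu$. The linear map $J$ has the following properties.
\begin{itemize}
\item[(i)] $Jg$ does not change if we add a flat sequence to $g$ or replace $(g_n)$ by $(g_{n+1})$. Moreover, $J$ is bounded on any family that satisfies the estimates defining $\cE^\mu$ with a common $\sigma$ and common constants.
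\item[(ii)] If the $g_n$ are smooth, with all $C^l$ norms tempered and with a Taylor series independent of $n$, then $Jg=[g_0]$.
\item[(iii)] For $g'\in\cE^\nu$ and $\Theta\in\cM$, we have $J(gg')=[Jg\,Jg']$ and $J(g\circ\Theta)=[Jg\circ J\Theta]$, where $J\Theta$ is defined componentwise.
\end{itemize}
\end{proposition}

\begin{proof}
Proposition~\ref{p:key}(b) gives $\cP^\mu\cap\cN^\mu=\{0\}$, and hence uniqueness. By Lemma~\ref{l:flat} there is a flat $b$ with $L_\mu b=L_\mu g$, so for existence we may assume $L_\mu g=0$. Take $\sigma'$ with $\|g_n\|_{\sigma'}$ tempered, and take $\sigma,\eta$ as in Proposition~\ref{p:key}(c). The numbers $M_\tau=\sup_ne^{-\eta|n-\tau|}\|g_n\|_{\sigma'}$ are tempered and satisfy $M_{\tau+1}\le e^\eta M_\tau$. We obtain $P_\tau\in\cP^\mu$ with
\[
|P_\tau|+\cC_\tau(g_\tau-P_\tau)\le CM_\tau .
\]
By adding $f$ to the term $b_{\tau+1}$ of a solution, we see that
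\[
\cC_\tau(e^{-\mu}f\circ S)\le e^\eta\big(\cC_{\tau+1}(f)+\|f\|_\sigma\big).
\]
For $f=g_{\tau+1}-P_{\tau+1}$ this gives $\cC_\tau(g_\tau-P_{\tau+1})\le CM_\tau$. Hence $\cC_\tau(P_{\tau+1}-P_\tau)\le CM_\tau$, and Proposition~\ref{p:key}(b) yields $|P_{\tau+1}-P_\tau|\le Ce^{-c\tau}M_\tau$. So $P_\tau$ converges exponentially fast to some $P\in\cP^\mu$, and
\begin{equation}\label{Jbound}
|P|\le C\sum_{\tau\ge0}e^{-c\tau}M_\tau .
\end{equation}
The sequence equal to $P-P_\tau$ for $n\le\tau$ and to $0$ afterwards shows that $\cC_\tau(P_\tau-P)\le Ce^{\eta\tau}|P_\tau-P|$. This is bounded once $\eta$ is decreased. Thus $g-P\in\cN^\mu$.

Property (i) follows from \eqref{Jbound} and the inequality $\cC_\tau(f)\le\cC_{\tau+1}(f)$. In (ii), the difference between $g$ and its Taylor polynomial of a large degree is in $\cN^\mu$ by \eqref{approx}. All terms of that polynomial have weight $\mu$, because $L_\mu g$ is flat, and the inessential ones are in $\cN^\mu$.

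For (iii), Lemma~\ref{l:ideal} shows that
\[
gg'-Jg\,Jg'=(g-Jg)g'+Jg\,(g'-Jg')\in\cN^{\mu+\nu},
\]
which gives the first formula. The same lemma gives $J(g\circ\Theta)=J((Jg)\circ\Theta)$. As $(Jg)\circ\Theta$ is a polynomial in the components of $\Theta$, the second formula follows from the first.
\end{proof}

\begin{corollary}\label{c:group}
$\GG_s$ is a group, and $h\mapsto[h]$ is a homomorphism onto it from the group of invertible resonant formal maps.
\end{corollary}

\begin{proof}
By \eqref{borel}, resonant formal maps $h,h'$ are the Taylor series of smooth maps $Q\to Q'$, which are constant elements of $\cM$. Properties (ii) and (iii) give $[h\circ h']=[[h]\circ[h']]$.
\end{proof}

\section{Smooth classification under exponential dichotomy}\label{s:exp}

\subsection{The main theorem}
A sequence $(h_n)$ in $\GG_s$ is \emph{bounded} if the coefficients of $h_n$ and of $h_n^{-1}$ are bounded.

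\begin{theorem}\label{t:main}
Let $s\ge1$, and let $F$ and $G$ be systems with exponents $\lambda$ in normal form. The following properties are equivalent:
\begin{itemize}
\item[(A)] $F$ and $G$ are $C^{s+}$ conjugate;
\item[(B)] there is a bounded sequence $(h_n)$ in $\GG_s$ with $h_{n+1}\cdot[F_n]=[G_n]\cdot h_n$ for all $n\in\Z^+$.
\end{itemize}
If $F$ and $G$ are autonomous, then they are conjugate by a single local diffeomorphism of class $C^{s+}$ fixing $0$ if and only if $[F]$ and $[G]$ are conjugate in $\GG_s$.
\end{theorem}

For the implication from (B) to (A) we need one more linear result.

\begin{lemma}\label{l:solve}
Let $(F_n)_{n\in\Z}$ be in normal form. Let $Y_n$ be vector fields, bounded in every $C^l$ near $0$, with resonant Taylor series and $[Y_n]=0$. For every $\sigma$, the equation
\begin{equation}\label{hom}
(DF_n)^{-1}\,(Z_{n+1}\circ F_n)-Z_n=Y_n,\qquad n\in\Z,
\end{equation}
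has a solution near $0$ that is bounded in $C^\sigma$ and vanishes at $0$. If the data do not depend on $n$, neither does $Z$. If the data depend smoothly on $\theta\in[0,1]$, with uniform bounds and fixed $A_n$, then the bounds on $Z$ are uniform and $Z_n$ is continuous in $(\theta,x)$.
\end{lemma}

\begin{proof}
Cut off $F_n-A_n$ and $Y_n$ outside a small ball, so that Lemma~\ref{l:flat} applies to the left-hand side $\cL Z$ of \eqref{hom}. Fix $\sigma'>\sigma$ and take $N$ from that lemma. Let $Y^0_\tau$ be the Taylor polynomial of $Y_\tau$ of degree $N$. We apply Proposition~\ref{p:key}(a), with $\mu=\lambda_i$, to the monomials of its $i$-th component. This gives vector fields $b^\tau_n$ with
\[
S^{-1}b^\tau_{n+1}\circ S-b^\tau_n=\delta_{n\tau}Y^0_\tau\ \text{ on }Q',\qquad\|b^\tau_n\|_{\sigma'}\le Ce^{-\eta|n-\tau|}.
\]
Take $\Phi^\tau_n,\Psi^\tau_n$ from Lemma~\ref{l:temp}, with values in $Q'$, and put $T^\tau_n=(D\Phi^\tau_n\,b^\tau_n)\circ\Psi^\tau_n$. Write $y=\Psi^\tau_n(x)$. By \eqref{lin}, as functions of $x$,
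\[
\Psi^\tau_{n+1}(F_n(x))\sim Sy,\qquad DF_n(x)^{-1}D\Phi^\tau_{n+1}(Sy)\sim D\Phi^\tau_n(y)S^{-1}.
\]
Together with the bounds of Lemma~\ref{l:temp} and the Lipschitz bound on $b^\tau_{n+1}$, this yields
\[
\|T^\tau_n\|_{\sigma'}+\|(\cL T^\tau)_n-\delta_{n\tau}Y_\tau\|_{\sigma',N}\le Ce^{-\eta|n-\tau|/2}.
\]
Thus $T=\sum_\tau T^\tau$ is bounded in $C^{\sigma'}$, and $Y-\cL T$ is bounded in $\|\cdot\|_{\sigma',N}$. Lemma~\ref{l:flat} corrects $T$ to a solution $Z$.

The vectors $Z_n(0)$ form a bounded two-sided orbit of $(A_n)$, so they vanish. For autonomous data the construction commutes with shifts of time. With a parameter, we choose all cut-offs independently of $\theta$, and the series above converge locally uniformly in $(\theta,x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume (A). Let $\Phi,\Psi$ and $\tilde\Phi,\tilde\Psi$ be given by Lemma~\ref{l:temp} for $F$ and $G$ respectively, with $r$ small. For $\tau,n\in\Z^+$, put
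\[
\Theta^\tau_n=\tilde\Psi^\tau_{\tau+n}\circ H_{\tau+n}\circ\Phi^\tau_{\tau+n},\qquad
\bar\Theta^\tau_n=\Psi^\tau_{\tau+n}\circ H_{\tau+n}^{-1}\circ\tilde\Phi^\tau_{\tau+n}.
\]
By \eqref{conj} and \eqref{lin}, both $\Theta^\tau$ and $\bar\Theta^\tau$ belong to $\cM$, with constants independent of $\tau$. By Proposition~\ref{p:jet}(i), the polynomial maps $h_\tau=J\Theta^\tau$ and $\bar h_\tau=J\bar\Theta^\tau$ have bounded coefficients. Up to a flat sequence, $\bar\Theta^\tau_n\circ\Theta^\tau_n$ equals $\Psi^\tau_{\tau+n}\circ\Phi^\tau_{\tau+n}\sim\Id$. Hence $[\bar h_\tau\circ h_\tau]=\Id$, and $(h_\tau)$ is a bounded sequence in $\GG_s$.

Fix $\tau$, and let $U,V\colon Q\to Q'$ be smooth maps with $U\sim S^{-1}F_\tau$ and $V\sim S^{-1}G_\tau$. Then $\Phi^{\tau+1}_j\circ U\sim\Phi^\tau_j$ and $V\circ\tilde\Psi^\tau_j\sim\tilde\Psi^{\tau+1}_j$ for all $j$. So the sequence $\Theta^{\tau+1}_n\circ U-V\circ\Theta^\tau_{n+1}$ is flat. Applying $J$, we get
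\[
h_{\tau+1}\cdot S^{-1}\cdot[F_\tau]=S^{-1}\cdot[G_\tau]\cdot h_\tau .
\]
Since $S$ is central in $\GG_s$, this is (B). If $F$, $G$ and $H$ are autonomous, then $\Theta^\tau$, and hence $h_\tau$, does not depend on $\tau$.

Conversely, assume (B). We replace $F_n$ by $h_{n+1}\circ F_n\circ h_n^{-1}$, where $h_n^{-1}$ now denotes the local inverse of the polynomial map $h_n$. By Corollary~\ref{c:group}, we then have $[F_n]=[G_n]$. Extend both systems to $n<0$, by $S$ in general and as constant sequences in the autonomous case. For $\theta\in[0,1]$, put
\[
F^\theta_n=F_n+\theta(G_n-F_n),\qquad Y^\theta_n=(DF^\theta_n)^{-1}(G_n-F_n).
\]
The system $F^\theta$ is in normal form and its linear part does not depend on $\theta$. The Taylor series of $Y^\theta_n$ is resonant, and $[Y^\theta_n]=0$ because the series without essential terms form an ideal. Lemma~\ref{l:solve} gives $Z^\theta_n$ with
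\[
Z^\theta_{n+1}\circ F^\theta_n=\partial_\theta F^\theta_n+DF^\theta_n\,Z^\theta_n .
\]
Define $H^\theta_n$ by $\partial_\theta H^\theta_n=Z^\theta_n\circ H^\theta_n$ and $H^0_n=\Id$. The fields $Z^\theta_n$ vanish at $0$ and are bounded in $C^\sigma$, with $\sigma>1$. Hence the maps $H^\theta_n$ and their inverses are defined and bounded in $C^\sigma$ on a common neighbourhood of $0$. Both $H^\theta_{n+1}(F_n(x))$ and $F^\theta_n(H^\theta_n(x))$ solve $\partial_\theta y=Z^\theta_{n+1}(y)$ with $y(0)=F_n(x)$, so they coincide. Thus $H^1$ is the required conjugacy, and it is autonomous when the data are.
\end{proof}

\subsection{Consequences}
Call $\chi(m)$ a \emph{threshold} if $x^m$ has degree at least two and its weight is one of the $\lambda_i$. By Proposition~\ref{p:chi}(a), a bounded interval contains only finitely many thresholds. Condition (B) changes only when $s$ reaches a threshold. This gives the following.

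\begin{corollary}
If two systems with exponents $\lambda$ are $C^{1+}$ conjugate, then the supremum of those $s$ for which they are $C^{s+}$ conjugate is a threshold or is infinite. If an integer $l\ge2$ is not a threshold, then two germs in normal form are $C^l$ conjugate if and only if their truncations are conjugate in $\GG_l$.
\end{corollary}

For $s=1$, no preliminary normalization is needed.

\begin{corollary}\label{c:one}
Let $F$ and $G$ be $C^\infty$ local diffeomorphisms fixing $0$, with hyperbolic linear parts $A$ and $\tilde A$. Let $E^-$ and $E^+$ be the stable and unstable spaces of $A$. Then $F$ and $G$ are $C^{1,\beta}$ conjugate for some $\beta>0$ if and only if there are an invertible matrix $T$ with $TA=\tilde AT$ and a bilinear map $\Xi\colon E^-\times E^+\to\R^d$ such that
\[
\Xi(Ax,Ay)-\tilde A\,\Xi(x,y)=D^2G(0)(Tx,Ty)-T\,D^2F(0)(x,y)
\]
for all $x\in E^-$ and $y\in E^+$.
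\end{corollary}

\begin{proof}
Either property implies that $A$ and $\tilde A$ are similar. The second one says that, for some smooth local diffeomorphism $H$ fixing $0$, the maps $H\circ F$ and $G\circ H$ have the same derivative at $0$ and the same second derivative on $E^-\times E^+$. This is invariant under smooth changes of coordinates. So we may assume that $F$ and $G$ are in normal form with the same exponents. Then $T$ commutes with $S$, and $\Xi$ can be replaced by its resonant part. By Proposition~\ref{p:chi}(a), the nonlinear essential monomials for $s=1$ are the products of one stable and one unstable variable. Hence the condition says that $[F]$ and $[G]$ are conjugate in $\GG_1$.
\end{proof}

\begin{example}
Let $x,y,z$ be vector variables and $B$ a bilinear map, and put
\[
F_B(x,y,z)=(e^{-1}x,\ e^2y,\ ez+B(x,y)).
\]
By Corollary~\ref{c:one}, $F_B$ and $F_{B'}$ are $C^{1+}$ conjugate exactly when $B'(T_1x,T_2y)=T_3B(x,y)$ for some invertible $T_1,T_2,T_3$. So the $C^{1+}$ classification contains the linear classification of tensors of order three.
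\end{example}

\begin{example}
Let $d\ge3$, let $\lambda_i=-2^i$ for $i<d$, and let $\lambda_d=\lambda_1+\dots+\lambda_{d-1}$. By Proposition~\ref{p:chi}(b), the monomial $x_1\cdots x_{d-1}$ has critical exponent $2-2^{2-d}$. If we add it to the last component of $S$, we obtain a germ that is $C^{s+}$ conjugate to $S$ exactly when $s<2-2^{2-d}$. In particular, $C^2$ conjugacy detects a term of degree $d-1$.
\end{example}

\section{Smooth classification under polynomial dichotomy}\label{s:pol}

We say that $F_n=A_n+g_n$, $n\ge1$, has \emph{polynomial exponents $\lambda$} if the following conditions hold:
\begin{itemize}
\item the matrices $A_n$ are invertible, commute with $\Lambda$, and satisfy
\begin{equation}\label{pol}
\|(n/\tau)^{-\Lambda}\cA(n,\tau)\|\le C_\eps\max\{n/\tau,\tau/n\}^\eps
\end{equation}
for all $n,\tau\ge1$ and $\eps>0$;
\item $g_n(0)=0$, $Dg_n(0)=0$ and, on a common neighbourhood of $0$, we have $\|g_n\|_{C^l}\le C_l/n$ for every $l$.
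\end{itemize}
In the terminology of \cite{BDZ}, the linear part has a uniform strong polynomial dichotomy with spectrum $\{\lambda_1,\dots,\lambda_d\}$. The factor $1/n$ is the one used there. Put $n_j=\lceil e^j\rceil$ and $\tilde F_j=\cF(n_{j+1},n_j)$ for $j\in\Z^+$, and define $\tilde G_j$ in the same way.

\begin{theorem}\label{t:pol}
Let $s\ge1$, and let $F$ and $G$ have polynomial exponents $\lambda$. Then $\tilde F$ and $\tilde G$ are systems with exponents $\lambda$. Moreover, $F$ and $G$ are $C^{s+}$ conjugate if and only if normal forms of $\tilde F$ and $\tilde G$ satisfy condition {\rm(B)} of Theorem~{\rm\ref{t:main}}.
\end{theorem}

\begin{proof}
Let $n_j\le n\le n_{j+1}$. By \eqref{pol}, the matrices $\cA(n,n_j)^{\pm1}$ are uniformly bounded. The map $\cA(n_j,n)\circ\cF(n,n_j)$ is the composition of the $O(e^j)$ maps
\[
\Id+\cA(n_j,i+1)\circ g_i\circ\cA(i,n_j),\qquad n_j\le i<n .
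\]
These maps and their inverses fix $0$ and are $\Id+O(e^{-j})$ in every $C^l$. By Gronwall's lemma and induction on $l$, the maps $\cF(n,n_j)^{\pm1}$ are bounded in every $C^l$ on a common neighbourhood of $0$. Since $1\le n_je^{-j}\le2$, condition \eqref{pol} gives \eqref{exp} for $\tilde F$. The same holds for $G$.

A $C^{s+}$ conjugacy $(H_n)$ between $F$ and $G$ gives one between $\tilde F$ and $\tilde G$, namely $(H_{n_j})$. Conversely, a $C^{s+}$ conjugacy $(\tilde H_j)$ between $\tilde F$ and $\tilde G$ gives one between $F$ and $G$, namely
\[
H_n=\cG(n,n_j)\circ\tilde H_j\circ\cF(n_j,n),\qquad n_j\le n<n_{j+1}.
\]
It remains to apply Theorem~\ref{t:main}.
\end{proof}

\section{The case of continuous time}\label{s:cont}

\subsection{Vector fields}
Consider a $C^\infty$ vector field with a hyperbolic zero, and let the $\lambda_i$ be the real parts of its eigenvalues. By the Poincar\'e--Dulac theorem and \eqref{borel}, its Taylor series is resonant in suitable smooth coordinates.

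\begin{theorem}
Let $s\ge1$, and let $X$ and $\tilde X$ be two such vector fields, with the same $\lambda$ and with resonant Taylor series. Their local flows are conjugate by a local diffeomorphism of class $C^{s+}$ fixing $0$ if and only if $[h_*X]=[\tilde X]$ for some $h\in\GG_s$.
\end{theorem}

\begin{proof}
Let $H$ conjugate the flows $\varphi^t$ and $\tilde\varphi^t$. Define $\Theta=\Theta^0$ and $h=J\Theta\in\GG_s$ for the time-one maps, as in the proof of Theorem~\ref{t:main}. For $|t|\le1$, take smooth maps $U,V\colon Q\to Q'$ with $U\sim\varphi^t$ and $V\sim\tilde\varphi^t$. Their Taylor series commute with those of $\Phi^0_n$ and $\tilde\Psi^0_n$ respectively, so $\Theta\circ U-V\circ\Theta$ is flat. Hence $[h\circ\varphi^t\circ h^{-1}]=[\tilde\varphi^t]$, and we differentiate at $t=0$.

Conversely, we may assume $[X]=[\tilde X]$. Let $\varphi^t_\theta$ be the flow of $X^\theta=X+\theta(\tilde X-X)$. Lemma~\ref{l:solve} gives $Z_0^\theta$ with $(\varphi^1_\theta)^*Z^\theta_0-Z^\theta_0=\tilde X-X$. Put $Z^\theta=\int_0^1(\varphi^t_\theta)^*Z^\theta_0\,dt$. Differentiating $(\varphi^t_\theta)^*Z^\theta$ at $t=0$, we find
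\[
DZ^\theta\,X^\theta-DX^\theta\,Z^\theta=\partial_\theta X^\theta .
\]
Let $\partial_\theta H^\theta=Z^\theta\circ H^\theta$ and $H^0=\Id$. Then $E^\theta=DH^\theta X-X^\theta\circ H^\theta$ satisfies $\partial_\theta E^\theta=(DZ^\theta\circ H^\theta)E^\theta$ and $E^0=0$. So $E^1=0$, and the $C^\sigma$ map $H^1$ conjugates the flows.
\end{proof}

\subsection{Equations with polynomial behaviour}
Consider the equation
\begin{equation}\label{ode}
x'=t^{-1}X(t,x),\qquad t\ge1,
\end{equation}
where $X$ is continuous, $X(t,0)=0$, and $X(t,\cdot)$ is bounded in every $C^l$ near $0$. Assume that the evolution family of the linear part commutes with $\Lambda$ and satisfies \eqref{pol} for real times. Let $\varphi(t,\tau)$ be the solution operator. Two such equations are \emph{$C^{s+}$ conjugate} if there are maps $H_t$, bounded as in Definition~\ref{d:conj}, with $H_t\circ\varphi(t,\tau)=\tilde\varphi(t,\tau)\circ H_\tau$ for $\tau\le t\le e\tau$.

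\begin{theorem}\label{t:ode}
Let $s\ge1$. Two equations of the form \eqref{ode} are $C^{s+}$ conjugate if and only if normal forms of the systems $\varphi(e^{j+1},e^j)$ and $\tilde\varphi(e^{j+1},e^j)$, $j\in\Z^+$, satisfy condition {\rm(B)} of Theorem~{\rm\ref{t:main}}.
\end{theorem}

\begin{proof}
In the time $\log t$, the right-hand sides are bounded in every $C^l$. Hence so are $\varphi(t,\tau)^{\pm1}$ and $\tilde\varphi(t,\tau)^{\pm1}$ for $\tau\le t\le e\tau$. We now argue as for Theorem~\ref{t:pol}, with $H_t=\tilde\varphi(t,e^j)\circ\tilde H_j\circ\varphi(e^j,t)$ for $e^j\le t<e^{j+1}$.
\end{proof}

\begin{example}
For a bounded continuous function $\alpha\colon[1,\infty)\to\R^2$, consider
\[
tx_1'=-x_1+\alpha_1(t)x_1^2x_2,\qquad tx_2'=x_2+\alpha_2(t)x_1x_2^2 .
\]
The linear part is that of \cite[Example 2]{BDZ}. The thresholds are $2,3,4,\dots$, so all these equations are $C^{s+}$ conjugate for $s<2$. For $2\le s<3$, the group $\GG_s$ consists of the maps $T\circ U_\gamma$, where $T$ is diagonal, $\gamma\in\R^2$ and $U_\gamma(x)=x+x_1x_2(\gamma_1x_1,\gamma_2x_2)$. We have $U_\gamma\cdot U_{\gamma'}=U_{\gamma+\gamma'}$ and $T^{-1}U_\gamma T=U_{(\det T)\gamma}$. By Theorem~\ref{t:ode}, the equations given by $\alpha$ and $\tilde\alpha$ are then $C^{s+}$ conjugate if and only if
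\[
\sup_{t\ge1}\Big|\int_1^t\big(\alpha(\tau)-c\,\tilde\alpha(\tau)\big)\frac{d\tau}{\tau}\Big|<\infty\quad\text{for some }c\ne0 .
\]
\end{example}

\section{Appendix A}

Here we prove Proposition~\ref{p:key}. In parts (b) and (c) we translate time, so that the source is at time $0$ and the sequences are indexed by $n\ge-\tau$. No constant will depend on $\tau$.

\subsection{The network}
A \emph{state} is a point $z=(t,p)\in\R\times\R^d$ such that $u_i:=\lambda_i(p_i-t)\ge0$ for all $i$. We call $t$ the \emph{time} and the $p_i$ the \emph{anchors}, and we put $v_i=|p_i-t|$. A polygonal path of states is \emph{admissible} if, on each segment, every anchor is constant or coincides with $t$. Escape routes are exactly the $u$-projections of admissible paths with $|u|\to\infty$. Indeed, to lift a route, define $t$ on each segment by $du_i=-\lambda_i\,dt$ for the non-vanishing coordinates. Dilations preserve admissibility.

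Let $\Gamma$ be the graph whose vertices are the integer states, with an edge from $(n,p)$ to $(n+1,p')$ whenever the segment between them is admissible. We also write a vertex as $(n,v)\in\Z\times(\Z^+)^d$, and we put $o=(0,0)$. Let $\mathbf 1^-$ and $\mathbf 1^+$ be the indicator vectors of the stable and the unstable indices. There is an edge from $(n,v)$ to $(n+1,v')$ exactly when
\[
(v-\mathbf 1^+)_+=(v'-\mathbf 1^-)_+ ,
\]
where positive parts are taken coordinatewise. The vertices $(n,v)$ and $(n+1,v')$ for which these expressions equal a given $w\in(\Z^+)^d$ form the \emph{left} and \emph{right} sides of the \emph{junction} $(n,w)$. A junction spans a connected subgraph and has diameter $1$ in the coordinates $(t,p)$. Each vertex lies on the left of one junction and on the right of one junction. The graph is connected, since one can first move forward until the unstable $v_i$ vanish and then backward until the stable ones vanish as well.

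Applying $\lfloor\cdot\rfloor$ to $t$ and to all anchors turns an admissible path into a path in $\Gamma$. This \emph{rounding} moves each point by less than $1$ and preserves the relations $u_i=0$. Call a finite path in $\Gamma$ \emph{free} if every $u_i$ vanishes somewhere on it.

\begin{lemma}\label{l:scale}
Let $\gamma$ be a free path starting at a vertex $z$ of time $0$, and let $0\le r_1<r_2$. Then $\lfloor r_1z\rfloor$ and $\lfloor r_2z\rfloor$ are joined by a path in $\Gamma$ that stays within distance $2$ of $\bigcup_{r_1\le r\le r_2}r\gamma$.
\end{lemma}

\begin{proof}
By subdividing the interval, we may assume $(r_2-r_1)|z|\le1$. Then $\lfloor r_1z\rfloor$ is obtained from $\lfloor r_2z\rfloor$ by lowering some of the $v_i$ by one. The path $\lfloor r_2\gamma\rfloor$ is free. If we replace $v_i$ by $(v_i-1)_+$ along a free path, we get another free path, and the two paths meet where $v_i=0$. So their initial vertices are joined within their union. We do this once for each coordinate that has to be lowered.
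\end{proof}

\subsection{Functions and flows}
Fix $m$ and put $\kappa=\mu-\langle m,\lambda\rangle$. The function
\[
W_{\sigma,\eta}(z)=\sigma|u|-\langle m,u\rangle+\kappa t+\eta|t|
\]
is Lipschitz and positively homogeneous. For $\eta\ge0$ it is convex, so an upper bound at the ends of an edge holds along the edge.

Let $\xi$ be a smooth function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put $\xi_{i,j}(x)=\xi(e^{|\lambda_i|j}x_i)$ and $\xi_v=\prod_i\xi_{i,v_i}$. To a vertex $z=(n,v)$ we attach the function $\psi_z=e^{\kappa n}x^m\xi_v$. Rescaling the variables gives
\[
e^{\eta|n|}\|\psi_z\|_\sigma\le Ce^{W_{\sigma,\eta}(z)} .
\]
For every edge $(z,z')$ we have $e^{-\mu}\psi_{z'}\circ S=\psi_z$ on $Q'$.

A \emph{flow} is a real function $\beta$ on the edges, which are oriented forward in time. Its divergence $\dv\beta(z)$ is the outgoing sum minus the incoming sum at $z$. Suppose that $\sigma_1>\sigma$ and
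\begin{equation}\label{cap}
|\beta(z,z')|\le Me^{-W_{\sigma_1,\eta}(z')}\quad\text{for all edges.}
\end{equation}
Let $b_n=\sum\beta(z,z')\psi_{z'}$, where the sum is over the edges ending at time $n$. As $\sum_ve^{-(\sigma_1-\sigma)|u|}<\infty$, we obtain
\begin{equation}\label{synth}
\|b_n\|_\sigma\le CMe^{-\eta|n|},\qquad (L_\mu b)_n=\sum_v\dv\beta(n,v)\,\psi_{(n,v)}\ \text{ on }Q' .
\end{equation}

We now go in the opposite direction. For $j\ge0$, let $\Pi_{i,j}$ be Lagrange interpolation in the variable $x_i$ at the $k+1$ nodes $e^{-|\lambda_i|j}l/k$, $0\le l\le k$. Let $\Pi_{i,-1}=0$, and put
\[
\Delta_v=\prod_i(\Pi_{i,v_i}-\Pi_{i,v_i-1}),\qquad\Pi_v=\prod_i\Pi_{i,v_i}=\sum_{v'\le v}\Delta_{v'} .
\]
For $g\in C^\sigma(Q)$, the polynomial $\Delta_vg$ has degree at most $k$ in each variable, and
\[
|\Delta_vg|\le Ce^{-\sigma|u|}\|g\|_\sigma\quad\text{on the box }\{|x_i|\le e^{-u_i}\text{ for all }i\}.
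\]
Indeed, if $v\ne0$, choose $i$ with $u_i=|u|$. The $i$-th factor of $\Delta_v$ annihilates the Taylor polynomial of $g$ of degree $k$ in $x_i$ at $x_i=0$, and the remainder is $O(e^{-\sigma u_i}\|g\|_\sigma)$ at the nodes. Each factor is bounded on the box in terms of the values at its nodes.

Given a sequence $(g_n)$ and $m\in\{0,\dots,k\}^d$, let $\rho(n,v)$ be $e^{-\kappa n}$ times the coefficient of $x^m$ in $\Delta_vg_n$. The last estimate gives
\begin{equation}\label{rho}
|\rho(z)|\le Ce^{-W_{\sigma,0}(z)}\|g_n\|_\sigma,\qquad z=(n,v).
\end{equation}
Suppose that $(L_\mu g)_n=f$ is a polynomial of degree at most $k$ in each variable, with coefficient $f_m$ at $x^m$. The nodes of $\Pi_{w+\mathbf 1^+}$ lie in $Q'$, and $\Pi_{w+\mathbf 1^+}(g_{n+1}\circ S)=(\Pi_{w+\mathbf 1^-}g_{n+1})\circ S$. Hence, for every $w$,
\[
\sum_{v'\le w+\mathbf 1^-}\rho(n+1,v')-\sum_{v\le w+\mathbf 1^+}\rho(n,v)=e^{-\kappa n}f_m .
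\]
The vertices occurring here are those of the junctions $(n,w')$ with $w'\le w$. By induction on $w$, the junction $(n,w)$ satisfies the balance law
\begin{equation}\label{bal}
\sum_{\rm right}\rho-\sum_{\rm left}\rho=e^{-\kappa n}f_m\,\delta_{w0}.
\end{equation}

\subsection{Proof of Proposition~\ref{p:key}(a)}
Fix $\sigma_1>\sigma$. It suffices to find $\eta>0$ and an infinite connected subgraph containing $o$ on which $W_{\sigma_1,\eta}$ is bounded above. By K\"onig's lemma, such a subgraph contains an infinite simple path from $o$. The unit flow along this path satisfies \eqref{cap} and has divergence $\delta_o$, so \eqref{synth} gives the result.

If $\kappa\ne0$, we take $\eta<|\kappa|$ and the vertices $(n,0)$ with $\kappa n\le0$. Now let $\kappa=0$, so that $\chi(m)>\sigma_1$. Rounding gives an infinite path in $\Gamma$ on which $|u|\to\infty$ and $W_{\sigma_1,0}\le-\delta|u|<0$, for some $\delta>0$.

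Suppose first that some $u_i$ is eventually positive. Then $p_i$ is eventually constant, so $|t|\le C(1+|u|)$ on the path. Thus $W_{\sigma_1,\eta}$ is bounded above on it for small $\eta$, and we join the path to $o$.

Otherwise the path contains a free piece $\gamma$. We translate $\gamma$ so that it starts at time $0$, and choose $\eta$ with $W_{\sigma_1,\eta}<0$ on $\gamma$. Then $W_{\sigma_1,\eta}\le0$ on $r\gamma$ for all $r\ge0$. Lemma~\ref{l:scale}, with $r_1=0$ and $r_2\to\infty$, provides the subgraph.\qed

\subsection{Proof of Proposition~\ref{p:key}(b)}
Suppose that $(L_\mu b)_n=\delta_{n0}P$ and $\|b_n\|_\sigma\le Me^{-\eta|n|}$ for $n\ge-\tau$. Clearly $|P|\le CM$, so we may assume that $\tau$ is large. Fix $x^m\in\cP^\mu$, so that $\kappa=0$, and fix $\sigma_1<\sigma$.

There is $D_0$ such that $|u|\le D_0$ on every admissible path that starts at $o$ and stays in $\{W_{\sigma_1,0}\le1\}$. Otherwise, we could round such paths and apply K\"onig's lemma in the quotient of $\Gamma$ by time translations. This would give an escape route on which $W_{\sigma_1,0}$ is bounded above, and hence $\chi(m)\ge\sigma_1>s$, a contradiction.

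Let $W=W_{\sigma_1,\eta/2}$. For $\ell>0$, let $K$ be the component of $o$ in the subgraph $\{W<\ell\}$. By dilation, $|u|\le D_0\ell$ on $K$. The inequality $W<\ell$ then gives $|n|\le D_1\ell$ on $K$, for some constant $D_1$. Take $\ell=\tau/(2D_1)$. For large $\tau$, the finite set $K$ contains the junction $(0,0)$.

Define $\rho$ from the sequence $b$. For each junction, take the sum of $\rho$ over its right vertices in $K$ minus the sum over its left vertices in $K$. These quantities add up to zero. By \eqref{bal}, the junctions contained in $K$ contribute $P_m$ in total. Any other junction that meets $K$ contains a vertex with $W\ge\ell$, so $W\ge\ell-C$ on all of it. By \eqref{rho},
\[
|P_m|\le CMe^{-\ell}\sum_{(n,v)}e^{-(\sigma-\sigma_1)|u|-\eta|n|/2}\le CMe^{-\tau/(2D_1)}.
\]
This proves (b).\qed

\subsection{Proof of Proposition~\ref{p:key}(c)}
We may assume $M=1$. Thus $(L_\mu g)_n=0$ and $\|g_n\|_{\sigma'}\le e^{\eta|n|}$ for $n\ge-\tau$.

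\emph{Step 1: removal of the interpolation remainders.} This is a decomposition of Whitney type. Put
\[
R_{i,j}=(\xi_{i,j}-\xi_{i,j+1})(\Id-\Pi_{i,j})\quad(j\ge0),\qquad R_{i,j}=0\quad(j<0),
\]
and let $\delta=e^{-|\lambda_i|j}$. Consider a box in $Q$ given by $|x_i|\le\min\{1,3\delta\}$ and by a cube of side $\delta$ in the other variables. The operator $R_{i,j}$ acts on functions on this box and annihilates polynomials of total degree at most $k$. After dilation by $1/\delta$, it is bounded on $C^{\sigma'}$ uniformly in $j$. After the same dilation, a function $f$ minus its Taylor polynomial at the centre of the box has $C^{\sigma'}$ norm at most $C\delta^{\sigma'}\|f\|_{\sigma'}$. It follows that $\|R_{i,j}f\|_0\le C\delta^{\sigma'}\|f\|_{\sigma'}$ and $\|R_{i,j}f\|_{\sigma'}\le C\|f\|_{\sigma'}$ on $Q$. By interpolation,
\begin{equation}\label{rem}
\|R_{i,j}f\|_{\sigma_1}\le Ce^{-(\sigma'-\sigma_1)|\lambda_i|j}\|f\|_{\sigma'}\qquad(\sigma_1<\sigma').
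\end{equation}
So $R_i=\sum_jR_{i,j}$ is bounded from $C^{\sigma'}(Q)$ to $C^{\sigma_1}(Q)$. From $L_\mu g=0$ we get
\[
e^{-\mu}(R_{i,j\pm1}g_{n+1})\circ S=R_{i,j}g_n\quad\text{on }Q',\qquad j\in\Z,
\]
with the plus sign for stable $i$ and the minus sign for unstable $i$. When one of the two indices equals $-1$, both sides vanish because $\xi=1$ on $[-1,1]$. In particular, $L_\mu((\Id-R_i)g)=0$.

For stable $i$, put $b_n=\sum_{j\ge n}R_{i,j}g_n$ for $n\ge1$, and $b_n=0$ otherwise. For unstable $i$, put $b_n=-\sum_{j\ge|n|}R_{i,j}g_n$ for $n\le0$, and $b_n=0$ otherwise. In both cases $(L_\mu b)_n=\delta_{n0}R_ig_0$. By \eqref{rem}, the cost of $R_ig_0$ is bounded if $\eta$ is small.

We apply this for $i=1,\dots,d$ in turn, each time replacing $g$ by $(\Id-R_i)g$ and slightly lowering the H\"older exponent. We conclude that $g_0$ differs by a function of bounded cost from
\begin{equation}\label{model}
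(\Id-R_d)\cdots(\Id-R_1)g_0=\sum_v\xi_v\Delta_vg_0 .
\end{equation}
To see this identity, note that summation by parts gives $\Id-R_i=\sum_j\xi_{i,j}(\Pi_{i,j}-\Pi_{i,j-1})$ where $x_i\ne0$, and that both sides of \eqref{model} are continuous.

The right-hand side of \eqref{model} is the sum, over $m\in\{0,\dots,k\}^d$, of the functions $f^{(m)}=\sum_v\rho(0,v)\psi_{(0,v)}$. It now suffices to find, for each $m$, a bounded number $c_m$ such that $f^{(m)}-c_mx^m$ has bounded cost. Indeed, the terms $c_mx^m$ with $x^m\notin\cP^\mu$ have bounded cost by part (a), and the remaining terms form $P$.

\emph{Step 2: an estimate for cuts.} Fix $m$ and $\sigma_1\in(\sigma,\sigma')$, and let $W=W_{\sigma_1,\eta}$. By \eqref{rho} with exponent $\sigma'$, for small $\eta$ there is $\delta>0$ such that
\begin{equation}\label{cone}
|\rho(z)|\le Ce^{-W(z)-\delta(|v|+|n|)}\quad\text{whenever }|n|\le|v| .
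\end{equation}
Let $V$ be the set of vertices with $n\ge-\tau$. For a finite set $K\subset V$, let $q(K)$ be the sum of $\rho$ over the vertices of $K$ of time $0$. Let $\partial K$ be the set of edges of $\Gamma$ with exactly one end in $K$, and let $\ell(K)$ be the least value of $W$ at an end of such an edge, with $\ell(\emptyset)=\infty$. We claim that
\begin{equation}\label{cut}
|q(K)|\le C_0e^{-\ell(K)}\quad\text{if }o\notin K .
\end{equation}

Put $\ell=\ell(K)$ and $\ell'=\ell-2\operatorname{Lip}(W)$. A path in $\{W<\ell\}$ that starts in $K$ stays in $K$. By \eqref{cone}, the vertices of time $0$ with $W\ge\ell'$ contribute at most $Ce^{-\ell}$ to $q(K)$. Any other vertex $z\in K$ of time $0$ lies in a component $K'\subset K$ of the subgraph $\{W<\ell'\}$.

Suppose that $K'$ contains a free path $\gamma$ starting at $z$. If $\ell'>0$, then $W<\ell'$ on $r\gamma$ for $0\le r\le1$, and Lemma~\ref{l:scale} gives $o\in K$. If $\ell'\le0$, then $W<\ell'$ on $r\gamma$ for $r\ge1$, and the same lemma shows that $K$ is infinite. Both are impossible. Hence some $u_i$ is positive on all of $K'$, and so $p_i$ is constant on $K'$.

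Let $i$ be stable. Then $p_i<0$, so $|n|\le v_i$ at all vertices of $K'$ with $n\ge0$. For each junction $(n,w)$ with $n\ge0$, take the sum of $\rho$ over its left vertices in $K'$ minus the sum over its right vertices in $K'$. These quantities add up to $q(K')$. By \eqref{bal}, the junctions contained in $K'$ contribute nothing. On every other junction that meets $K'$ we have $W\ge\ell-C$. Thus \eqref{cone} gives
\[
|q(K')|\le Ce^{-\ell}\sum_{(n,v)\in K'}e^{-\delta(|v|+|n|)} .
\]
For unstable $i$, we obtain the same bound from the junctions with $n<0$. The components $K'$ are disjoint, so summation proves \eqref{cut}.

\emph{Step 3: construction of the flow.} Let $K_1,K_2\subset V$ be finite sets containing $o$. The boundaries of $K_1\setminus K_2$ and $K_2\setminus K_1$ lie in $\partial K_1\cup\partial K_2$. So \eqref{cut} yields
\[
|q(K_1)-q(K_2)|\le2C_0\max\{e^{-\ell(K_1)},e^{-\ell(K_2)}\}.
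\]
Hence the closed intervals with centre $q(K)$ and radius $2C_0e^{-\ell(K)}$, where $o\in K$, intersect pairwise. They therefore have a common point $c_m$. The choice $K=\{o\}$ shows that $|c_m|\le C$.

Let $\tilde q$ be the function on $V$ that equals $\rho-c_m\delta_o$ at time $0$ and vanishes at other times. We have shown that, for every finite $K\subset V$,
\[
\Big|\sum_{z\in K}\tilde q(z)\Big|\le2C_0e^{-\ell(K)}\le\sum_{(z,z')\in\partial K}C_1e^{-W(z')} .
\]
We now use Gale's theorem \cite{Gale} in the following form. In a finite graph with edge capacities, a function of total sum zero is the divergence of a flow bounded in modulus by the capacities, provided that its sum over each set of vertices is at most the total capacity of the boundary of that set. We apply it to a finite subset of $V$, with all other vertices of $\Gamma$ merged into one, and with capacities $C_1e^{-W(z')}$. Exhausting $V$ and passing to a diagonal subsequence, we get a flow $\beta$ that satisfies \eqref{cap} with $M=C_1$ and has divergence $\tilde q$ on $V$. By \eqref{synth}, the function $f^{(m)}-c_mx^m$ has bounded cost.\qed

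\section{Appendix B}

Here we prove Proposition~\ref{p:chi}. We lift escape routes to admissible paths as in Appendix A, and we call $\langle m,u\rangle/|u|$ the \emph{ratio}.

(a) If $I$ consists only of stable or only of unstable indices, then the ray spanned by the vector with coordinates $|\lambda_i|$ for $i\in I$, and $0$ otherwise, is an escape route. This gives the lower bounds.

On any escape route, the diameter of the set $\{t,p_1,\dots,p_d\}$ tends to infinity. When it first reaches a given large value, either the maximum of the set has just been increasing or the minimum has just been decreasing. Anchors move only together with $t$, so $t$ is then the largest or the smallest element. Hence all unstable or all stable $u_i$ vanish at that moment. This gives the upper bound.

(b) By symmetry, let $x^m$ contain only stable variables. Setting the unstable coordinates to zero does not decrease the ratio, and it gives an escape route whenever the lower limit is positive. So we may assume that all indices are stable. Eventually $u\ne0$, so the least anchor is eventually constant and $t\to\infty$.

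For large $T$, let $I_T=\{i:p_i<T\}$ at the last moment when $t=T$. These anchors never move again. Thus $I_T$ increases with $T$ and eventually equals a fixed set $I$. At these moments $u_i=|\lambda_i|T+O(1)$ for $i\in I$, and $u_i=0$ otherwise. So the lower limit of the ratio is at most $\chi_0(m)$.

(c) The two fractions in the statement are the ratios at
\[
u'=(a_1,\,a_2(1-\vartheta),\,0)\quad\text{and}\quad u''=(a_1\vartheta,\,0,\,a_3(1-\vartheta)).
\]
For the lower bound, fix $\vartheta$ and $r\in(1,1/\vartheta)$. Start at $t=1$, $p=(0,\vartheta,1)$. Carry $p_3$ to $r$, return to $t=\vartheta$, carry $p_2$ to $r\vartheta$, and go to $t=r$. The final state is $r$ times the initial one, so repeating this stage gives an escape route. As $r\to1$, the first stage tends to the segment $[u',u'']$. The sets $\{\langle m,u\rangle\ge c|u|\}$, $c\ge0$, are convex, so the ratio on this segment is least at an end.

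For the upper bound, replace $p_1$ by $\min\{p_1,p_2\}$. This preserves admissibility and $|u|$, and does not decrease the ratio. So we may assume $p_1\le p_2$. If $u_1$ vanishes at arbitrarily late moments, then the ratio there is $m_3\le\chi_0(m)$.

Otherwise we may assume that $p_1=0<t$. Then $u_3$ vanishes at arbitrarily late moments, since a constant $p_3$ would keep $u$ bounded. If $u_2$ is eventually positive, the ratio at these moments tends to $m_2+m_1a_1/a_2\le\chi_0(m)$. If $u_2$ and $u_3$ vanish together at arbitrarily late moments, the ratio there is $m_1\le\chi_0(m)$. In the remaining case there are arbitrarily late arcs that start with $u_2=0$, end with $u_3=0$, and have $u_2,u_3>0$ in between. On such an arc, the anchors $0<p_2<p_3$ are constant. Its ends are therefore multiples of $u''$ and $u'$, with $\vartheta=p_2/p_3$. This completes the proof.\qed

\begin{thebibliography}{99}

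\bibitem{BDZ} L. Backes, D. Dragi\v cevi\'c and W. Zhang, \emph{Smooth linearization of nonautonomous dynamics under polynomial behaviour}, arXiv:2210.04804.

\bibitem{BDZ2} L. Backes, D. Dragi\v cevi\'c and W. Zhang, \emph{Smooth linearization of nonautonomous dynamics under general dichotomic behaviour}, arXiv:2605.04184.

\bibitem{BLW} A. Banyaga, R. de la Llave and C. E. Wayne, \emph{Cohomology equations near hyperbolic points and geometric versions of Sternberg linearization theorem}, J. Geom. Anal. \textbf{6} (1996), 613--649.

\bibitem{Bel} G. R. Belitskii, \emph{Functional equations and conjugacy of local diffeomorphisms of a finite smoothness class}, Funct. Anal. Appl. \textbf{7} (1973), 268--277.

\bibitem{BK1} I. U. Bronstein and A. Ya. Kopanskii, \emph{Finitely smooth normal forms of vector fields in the vicinity of a rest point}, Lecture Notes in Math. \textbf{1520}, Springer, 1992, 157--172.

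\bibitem{BK2} I. U. Bronstein and A. Ya. Kopanskii, \emph{Smooth Invariant Manifolds and Normal Forms}, World Scientific, 1994.

\bibitem{Chen} K.-T. Chen, \emph{Equivalence and decomposition of vector fields about an elementary critical point}, Amer. J. Math. \textbf{85} (1963), 693--722.

\bibitem{CDS} L. V. Cuong, T. S. Doan and S. Siegmund, \emph{A Sternberg theorem for nonautonomous differential equations}, J. Dynam. Differential Equations \textbf{31} (2019), 1279--1299.

\bibitem{DZZ} D. Dragi\v cevi\'c, W. Zhang and W. Zhang, \emph{Smooth linearization of nonautonomous difference equations with a nonuniform dichotomy}, Math. Z. \textbf{292} (2019), 1175--1193.

\bibitem{Gale} D. Gale, \emph{A theorem on flows in networks}, Pacific J. Math. \textbf{7} (1957), 1073--1082.

\bibitem{Gro} D. M. Grobman, \emph{Topological classification of the neighborhood of a singular point in $n$-dimensional space}, Mat. Sb. \textbf{56} (1962), 77--94.

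\bibitem{Har1} P. Hartman, \emph{A lemma in the theory of structural stability of differential equations}, Proc. Amer. Math. Soc. \textbf{11} (1960), 610--620.

\bibitem{Har2} P. Hartman, \emph{On local homeomorphisms of Euclidean spaces}, Bol. Soc. Mat. Mexicana \textbf{5} (1960), 220--241.

\bibitem{KL} F. Kogelbauer and R. de la Llave, \emph{Existence and regularity of stable resonant spectral submanifolds and linearization maps}, arXiv:2609.18236.

\bibitem{KS} V. A. Kondratiev and V. S. Samovol, \emph{The linearization of an autonomous system in the neighborhood of a ``node''-type singular point}, Math. Notes \textbf{14} (1973), 1037--1042.

\bibitem{LL} W. Li and K. Lu, \emph{Sternberg theorems for random dynamical systems}, Comm. Pure Appl. Math. \textbf{58} (2005), 941--988.

\bibitem{Sam72} V. S. Samovol, \emph{Linearization of a system of differential equations in the neighborhood of a singular point}, Dokl. Akad. Nauk SSSR \textbf{206} (1972), 545--548.

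\bibitem{Sam82} V. S. Samovol, \emph{Equivalence of systems of differential equations in the neighborhood of a singular point}, Trudy Moskov. Mat. Obshch. \textbf{44} (1982), 213--234.

\bibitem{Sam89} V. S. Samovol, \emph{A necessary and sufficient condition of smooth linearization of autonomous planar systems in a neighborhood of a critical point}, Math. Notes \textbf{46} (1989), 543--550.

\bibitem{Sam91} V. S. Samovol, \emph{Test for $C^1$-smooth linearization of an autonomous system in a neighborhood of a nondegenerate singular point}, Math. Notes \textbf{49} (1991), 288--292.

\bibitem{Sam96} V. S. Samovol, \emph{A necessary condition for the local smooth linearization of a system of differential equations}, Dokl. Akad. Nauk \textbf{351} (1996), 169--171.

\bibitem{Sie} S. Siegmund, \emph{Normal forms for nonautonomous differential equations}, J. Differential Equations \textbf{178} (2002), 541--573.

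\bibitem{Ste} S. Sternberg, \emph{On the structure of local homeomorphisms of Euclidean $n$-space, II}, Amer. J. Math. \textbf{80} (1958), 623--631.

\bibitem{Sto} D. Stowe, \emph{Linearization in two dimensions}, J. Differential Equations \textbf{63} (1986), 183--226.

\bibitem{TL} Z. Tong and Y. Li, \emph{Complete characterization of planar $C^1$ linearizability and optimal conjugacy regularity}, arXiv:2609.21233.

\bibitem{ZLZ} W. Zhang, K. Lu and W. Zhang, \emph{Smooth invariant foliations without a bunching condition and Belitskii's $C^1$ linearization for random dynamical systems}, arXiv:2307.11284.

\end{thebibliography}
\end{document}
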